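\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\FT}{\mathrm{FT}}

\begin{document}

\title{Semi-flat complex structures on torus bundles and nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Yau's existence problem for complex structures in the case of torus bundles over surfaces. For $k\geq 2$, every orientable affine $T^{2k}$-bundle over a closed orientable surface is a complex manifold, whatever its monodromy and Euler class. This gives complex structures on nilmanifolds which have no left-invariant one, including the standard filiform nilmanifolds. The same semi-flat construction determines exactly which higher differentials of the Fr\"olicher spectral sequence can be non-zero in each dimension.
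\end{abstract}

\maketitle

\section{Introduction}

Yau \cite[Problem 52]{Yau} asked whether every closed almost complex manifold of real dimension at least six is a complex manifold. In dimension four this is false, and counterexamples occur already among $T^2$-bundles over $T^2$ \cite{FGG}. In higher dimensions no obstruction is known, and there are few general existence theorems. Nilmanifolds form a standard test. They are parallelizable, but only 18 of the 34 six-dimensional nilpotent Lie algebras have a complex structure \cite{Sal}, and filiform Lie algebras never do \cite{GR}. Whether the corresponding nilmanifolds carry some non-invariant complex structure has been an open question; see \cite{CG,SW}.

This paper approaches the problem through semi-flat structures, which locally resemble those of Lau, Tseng and Yau \cite{LTY}. They pass from the complex polarization of a torus bundle to a flat real one, and write the complex volume form as the Fourier--Mukai transform of the exponential of a two-form. Integrability is then read off on the base, and what remains is an open non-degeneracy condition on a matrix. Our structures can be described locally by this transform inside the fibers of a torus bundle over a Riemann surface. There integrability becomes a linear $\dbar$-equation for the mirror two-form. We allow that form to have poles. With sufficiently many poles the equation can be solved without losing non-degeneracy. Our main result is the following.

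\begin{theorem}[See Theorem \ref{thm:main2}] \label{thm:main}
Let $\Sigma$ be a compact Riemann surface and let $k\geq 2$. Every smooth $T^{2k}$-bundle over $\Sigma$ with structure group $T^{2k}\rtimes SL(2k,\Z)$ has a complex structure for which the projection is holomorphic.
\end{theorem}

The restriction $k\geq 2$ is necessary by \cite{FGG}. So in this class of manifolds the obstructions disappear exactly in the dimension predicted by Yau.

\begin{cor}[See Section \ref{sec:nil}] \label{cor:nil}
Every six-dimensional nilmanifold whose Lie algebra has abelian commutator ideal is a complex manifold. So is every standard filiform nilmanifold of even dimension at least six.
\end{cor}

The first statement covers 32 of the 34 six-dimensional types, including 14 of the 16 which have no left-invariant complex structure. To our knowledge these are the first nilmanifolds shown to be complex without having an invariant complex structure. We do not settle the two remaining types. Nor do we prescribe the homotopy class of the almost complex structure.

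The construction has a second application. Write $d_r^{p,q}:E_r^{p,q}\to E_r^{p+r,q-r+1}$ for the differentials of the Fr\"olicher spectral sequence.

\begin{theorem}[See Section \ref{sec:Fro}] \label{thm:Fro}
Let $r\geq 2$. There is a compact complex $n$-fold with $d_r^{p,q}\neq 0$ if and only if
$$0\leq p\leq n-r,\qquad r-1\leq q\leq n,\qquad (p,q)\notin\{(0,n),(n-r,r-1)\}.$$
It can be chosen with trivial canonical bundle. In particular, for every $n\geq 3$ there is an $n$-fold with $d_{n-1}\neq 0$.
\end{theorem}

Families of complex tori with trivial monodromy and varying complex structure go back to Blanchard \cite{Bl}, Calabi \cite{Cal} and Sommese \cite{So}. Principal torus bundles over curves were studied by Catanese \cite{Cat}. These are the closest precursors of Theorem \ref{thm:main}, and the new point is that the monodromy is arbitrary. Our analytic input is the asymptotically holomorphic theory of Donaldson \cite{Do} and Auroux \cite{Au}. Gaining integrability by inserting many bubbles is in the spirit of Taubes \cite{Ta}. The double cover in Theorem \ref{thm:main2}(3) is Fei's device \cite{Fei}.

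For the Fr\"olicher spectral sequence, early examples with non-zero higher differentials are in \cite{CFG}. Bigalke and Rollenske \cite{BR} obtained $d_r\neq 0$ for every $r$, in dimension $4r-2$. Stelzig \cite{St} posed the problem of reaching the optimal dimension $r+1$. We claim no novelty for threefolds. Some of our examples are deformations of solvmanifolds of Nakamura type \cite{Na}; see \cite{CGKM} for solvmanifolds in the setting of \cite{LTY}.

\section{Torus bundles and their polarizations}

In this section we fix notation. Throughout, $\Sigma$ is a compact connected Riemann surface with local coordinate $z$.

\begin{defn}
An affine torus bundle of rank $2k$ is a smooth bundle $\pi:X\to\Sigma$ with fiber $T^{2k}$ and structure group $T^{2k}\rtimes SL(2k,\Z)$.
\end{defn}

The linear parts of the transition maps define a local system of lattices $\Lambda$ and a flat oriented vector bundle $V=\Lambda\otimes\R$. Take a good cover $\{U_a\}$ of $\Sigma$ by discs. Then $X$ is glued from the pieces $(V/\Lambda)|_{U_a}$ using translations by smooth sections $g_{ab}=-g_{ba}$ of $V$. The sums $g_{ab}+g_{bc}+g_{ca}$ are sections of $\Lambda$, and they represent the Euler class in $H^2(\Sigma,\Lambda)$. Replacing $g_{ab}$ by $g_{ab}-u_a+u_b$, for smooth sections $u_a$ of $V$, does not change the smooth bundle $X$.

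\begin{defn}
A polarization of $V$ is a holomorphic vector bundle $Q$ of rank $k$ together with a smooth real-linear bundle isomorphism $\Phi:V\to Q$. It is said to be holomorphic if it takes flat local sections to holomorphic sections.
\end{defn}

The flat structure makes $\mathrm{Hom}_\R(V,Q)=V_\C^*\otimes Q$ a holomorphic bundle. A holomorphic polarization is thus a solution of the linear equation $\dbar\Phi=0$ which satisfies an open pointwise condition.

\section{Fourier--Mukai transform and complex structures}

In this section we explain why a holomorphic polarization is all that is needed. We begin with the local picture, which is a fiberwise form of the computation in \cite[Section 5]{LTY}.

Split local flat coordinates on the fiber as $(\theta_1,\dots,\theta_k,t_1,\dots,t_k)$, and let $\check\theta_j$ be dual to $\theta_j$. For a complex matrix $\mu(z)$, put $\check\omega=\sum\mu_{jl}\,d\check\theta_j\wedge dt_l$. Integration over the dual torus gives
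$$\FT(e^{\check\omega})=\int_{\check\theta}\exp\Big(\sum_j d\check\theta_j\wedge d\theta_j+\check\omega\Big)=\pm\bigwedge_j\Big(d\theta_j+\sum_l\mu_{jl}\,dt_l\Big).$$

\begin{prop}
The form $\Omega=dz\wedge\FT(e^{\check\omega})$ defines an almost complex structure if and only if $\mathrm{Im}\,\mu$ is invertible. It is closed if and only if $\dbar\mu=0$.
\end{prop}

\begin{proof}
The first condition says that $(\theta,t)\mapsto\theta+\mu t$ is a real isomorphism onto $\C^k$. The second says that the coefficients of $\FT(e^{\check\omega})$ are holomorphic in $z$. These coefficients are the minors of $\mu$, and they include its entries.
\end{proof}

The map $\Phi=(1,\mu)$ is then a local holomorphic polarization. A general holomorphic polarization has this form, in a suitable frame of $Q$, wherever its first $k$ columns are independent. Where they become dependent, $\mu$ has a pole but $\Phi$ stays regular. For this reason we work with $\Phi$ from now on.

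\begin{prop} \label{prop:cx}
Suppose that $V$ has a holomorphic polarization $\Phi:V\to Q$. Then $X$ has a complex structure for which $\pi$ is holomorphic, the fibers are complex tori, and
$$K_X\cong\pi^*(K_\Sigma\otimes\det Q^{-1}).$$
\end{prop}

\begin{proof}
Locally $\Phi(\Lambda)$ acts on $Q$ freely and properly by holomorphic translations. Hence $V/\Lambda\cong Q/\Phi(\Lambda)$ is a complex manifold with vertical tangent bundle $\pi^*Q$. It remains to make the gluing maps holomorphic.

Sections of $\Phi(\Lambda)$ are holomorphic, so the forms $\eta_{ab}=\dbar(\Phi g_{ab})$ are a \v Cech cocycle of $Q$-valued $(0,1)$-forms. By a partition of unity, $\eta_{ab}=\eta_a-\eta_b$. Since $U_a$ is a disc, we can solve $\dbar(\Phi u_a)=\eta_a$ for a smooth section $u_a$ of $V$. Then $\Phi(g_{ab}-u_a+u_b)$ is holomorphic. Translations act trivially on the vertical tangent bundle, which gives the formula for $K_X$.
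\end{proof}

In the case $X=V/\Lambda$, write $\theta$ for the vector of all $2k$ flat coordinates. The $(1,0)$-forms are then spanned by $dz$ and the components of $\Phi\,d\theta$.

\section{Polarizations with many poles}

In this section we collect three ingredients: algebraic models for $\Phi$, sections to substitute into them, and an estimate for $\dbar$.

Fix a Hermitian holomorphic line bundle $L$ on $\Sigma$ with positive curvature, and use $iF_L$ as K\"ahler form. Let $W$ be any Hermitian holomorphic line bundle, and identify $\overline W$ with $W^{-1}$ by the metric. For $N\geq 1$ put
\begin{align*}
V_2(W)&=W\oplus\cO, & Q_2(W)&=L^N\otimes(W\oplus\cO),\\
V_3(W)&=W^{-2}\oplus W^{-1}\oplus\cO, & Q_3(W)&=L^{2N}\otimes(\cO\oplus W\oplus W^2).
\end{align*}
For $x\in L^N$ and $y\in L^N\otimes W$ define real-linear maps $P_j(x,y):V_j(W)\to Q_j(W)$ by
\begin{equation} \label{eq:P}
P_2(x,y)v=\begin{pmatrix}xv_1+y\bar v_2\\ xv_2-y\bar v_1\end{pmatrix},\qquad
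P_3(x,y)v=\begin{pmatrix}y^2v_1-xy\,v_2+x^2\bar v_3\\ y^2v_2-xy(v_3+\bar v_3)-x^2\bar v_2\\ y^2\bar v_3+xy\,\bar v_2+x^2\bar v_1\end{pmatrix}.
\end{equation}
These come from the classical twistor descriptions of complex structures on $\R^4$ and $\R^6$. Note that $\bar x$ and $\bar y$ do not occur.

\begin{lemma} \label{lem:model}
Given $0<a<b$, there is $c>0$, independent of $N$, such that $|P_j(x,y)v|\geq c|v|$ for $j=2,3$ whenever $a\leq|(x,y)|\leq b$.
\end{lemma}

\begin{proof}
In unitary frames all the variables are complex numbers. By compactness it suffices to show that $P_j(x,y)$ is injective for $(x,y)\neq 0$. For $j=2$ we have $|P_2(x,y)v|^2=(|x|^2+|y|^2)|v|^2$.

For $j=3$, let $\beta$ be the alternating form on $\C^4$ with
$$\beta_{12}=v_1,\quad\beta_{13}=v_2,\quad\beta_{14}=v_3,\quad\beta_{23}=\bar v_3,\quad\beta_{24}=-\bar v_2,\quad\beta_{34}=\bar v_1.$$
Its Pfaffian is $|v|^2$. The vectors $a_i=ye_i-xe_{i+1}$, $i=1,2,3$, are linearly independent. The entries of $P_3(x,y)v$ are $\beta(a_1,a_2)$, $\beta(a_1,a_3)$ and $\beta(a_2,a_3)$. If they vanish, then $\beta$ has a three-dimensional isotropic subspace. So its Pfaffian is zero and $v=0$.
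\end{proof}

We use the following theorem. All norms in it refer to metrics which do not depend on $N$, and to their tensor powers.

\begin{theorem}[Donaldson \cite{Do}, Auroux \cite{Au}] \label{thm:DA}
Let $(M,\omega)$ be a closed symplectic manifold with a compatible almost complex structure. Let $L$ be a Hermitian line bundle with a unitary connection of curvature $-i\omega$, and let $G$ be a Hermitian vector bundle with a unitary connection. There are constants $a,b>0$ and, for all large $N$, smooth sections $s_N$ of $G\otimes L^N$ such that
$$|s_N|\leq b,\qquad|\dbar s_N|\leq b,$$
and $\nabla s_N$ is surjective at every point where $|s_N|<a$.
\end{theorem}

Take $M=\Sigma$ and $G=\cO\oplus W$. A map from a real plane to $\C^2$ is never surjective. Hence we obtain sections $x_N$ of $L^N$ and $y_N$ of $L^N\otimes W$ with
\begin{equation} \label{eq:xy}
a\leq|(x_N,y_N)|\leq b,\qquad|\dbar x_N|,\ |\dbar y_N|\leq b
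\end{equation}
everywhere on $\Sigma$.

The last ingredient is a standard estimate, whose proof we include.

\begin{lemma} \label{lem:dbar}
Let $G$ be a Hermitian holomorphic vector bundle on $\Sigma$. There is $C>0$ such that, for all large $N$, every smooth $(0,1)$-form $\eta$ with values in $G\otimes L^N$ equals $\dbar\Psi$ for a smooth section $\Psi$ with
$$\sup|\Psi|\leq CN^{-1/2}\sup|\eta|.$$
\end{lemma}

\begin{proof}
On $(0,1)$-forms with values in $G\otimes L^N$, the Weitzenb\"ock formula reads
$$2\dbar\dbar^*=\nabla^*\nabla+N+R.$$
Here $R$ is a Hermitian endomorphism given by the curvatures of $\Sigma$ and $G$, and it does not depend on $N$. For $N>2\sup|R|$ this operator is positive, so we can solve $\dbar\dbar^*u=\eta$.

At a maximum of $|u|$ we have $\mathrm{Re}\langle\nabla^*\nabla u,u\rangle\geq 0$. Therefore $\frac N2|u|^2\leq 2|\eta||u|$ at that point, and
$$\sup|u|\leq 4N^{-1}\sup|\eta|.$$

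Now multiply the metric of $\Sigma$ by $N$, keeping the fiber norm of $u$ unchanged. The equation becomes $\nabla^*\nabla u+(1+R/N)u=2\eta/N$. The curvatures and their derivatives are now bounded independently of $N$. So on unit discs, in radial gauge, this is a uniformly elliptic system with bounded smooth coefficients. The interior $W^{2,p}$ estimate with $p>2$ bounds the rescaled gradient by $C(\sup|u|+N^{-1}\sup|\eta|)$. In the original metric this says $\sup|\nabla u|\leq CN^{-1/2}\sup|\eta|$. Take $\Psi=\dbar^*u$.
\end{proof}

\section{Complex structures on torus bundles}

We now prove Theorem \ref{thm:main}. The proof also produces supersymmetric structures of Type IIB in the sense of \cite{LTY}. Such a structure on a complex $n$-fold consists of a holomorphic volume form $\Omega$ and a Hermitian form $\omega$ with $d(\omega^{n-1})=0$. Its conformal factor is the ratio of $\Omega\wedge\bar\Omega$ to $i^n\omega^n/n!$.

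\begin{theorem}[Theorem \ref{thm:main} in detail] \label{thm:main2}
Let $\pi:X\to\Sigma$ be an affine torus bundle of rank $2k\geq 4$, with lattice $\Lambda$ and flat bundle $V$.
\begin{enumerate}
\item $V$ has holomorphic polarizations $\Phi:V\to Q$ with $\deg Q$ arbitrarily large.
\item $X$ has a complex structure for which $\pi$ is holomorphic and the fibers are complex tori.
\item There is a branched double cover $p:\Sigma'\to\Sigma$ such that $p^*V/p^*\Lambda$ has a Type IIB structure with constant conformal factor.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Oriented real vector bundles of a given rank at least three on $\Sigma$ are classified by $w_2$. Both $V_2(W)$ and $V_3(W)$ have $w_2=\deg W$ modulo $2$. Choose $W$ with $\deg W\equiv w_2(V)$, and choose $j\in\{2,3\}$ with $j\equiv k$ modulo $2$. Then there is a smooth isomorphism of real bundles
$$\iota:V\longrightarrow V_j(W)\oplus V_2(\cO)^{\oplus(k-j)/2}.$$
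Fix $\iota$, and use it to give $V$ a metric. Neither is required to be compatible with the flat connection.

For each summand choose sections $(x_N,y_N)$ as in \eqref{eq:xy}. Let $\Phi_N$ be $\iota$ followed by the direct sum of the corresponding maps \eqref{eq:P}. Its target is
$$Q=Q_j(W)\oplus Q_2(\cO)^{\oplus(k-j)/2}.$$
By Lemma \ref{lem:model} there is $c>0$, independent of $N$, with
\begin{equation} \label{eq:lower}
|\Phi_Nv|\geq c|v|\qquad\text{for all }v\in V.
\end{equation}

Let $v$ be a flat local section of $V$. The components of $\iota v$ and their conjugates are smooth sections which do not depend on $N$. Each entry of $\Phi_Nv$ is a sum of such sections multiplied by monomials in $x_N,y_N$ of degree one or two. The Leibniz rule and \eqref{eq:xy} therefore give
$$\sup|\dbar\Phi_N|\leq C_1$$
with $C_1$ independent of $N$.

The bundle $V_\C^*\otimes Q$ is a direct sum of bundles $G\otimes L^N$ and $G\otimes L^{2N}$, with each $G$ independent of $N$. Applying Lemma \ref{lem:dbar} to each summand, we find $\Psi_N$ with
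$$\dbar\Psi_N=\dbar\Phi_N,\qquad\sup|\Psi_N|\leq C_2N^{-1/2}.$$
Then $\Phi=\Phi_N-\Psi_N$ is holomorphic. For large $N$, \eqref{eq:lower} shows that $\Phi$ is injective on every fiber of $V$. Both bundles have real rank $2k$, so $\Phi$ is a polarization. Finally, $\deg Q\to\infty$ as $N\to\infty$.

(2) This follows from (1) and Proposition \ref{prop:cx}.

(3) Take $\deg Q$ so large that $M=\det Q\otimes K_\Sigma^{-1}$ is very ample. Let $p$ be the double cover defined by a section of $M^2$ with simple zeros. Then
$$K_{\Sigma'}\cong p^*(K_\Sigma\otimes M)=p^*\det Q.$$
By Proposition \ref{prop:cx}, applied to $p^*\Phi$, the manifold $X'=p^*V/p^*\Lambda$ has a holomorphic volume form $\Omega$. It is invariant under the fiber translations. Write $\pi'$ for the projection of $X'$.

Choose a Hermitian metric on $p^*Q$ whose volume form corresponds to a flat volume form of $p^*V$. Its fundamental form defines a two-form $\omega_F=\sum h_{ab}(z)\,d\theta_a\wedge d\theta_b$ on $X'$, and $\omega_F^k$ is closed. The form $\omega_F$ has type $(1,1)$, because both the fibers and the horizontal leaves $\theta=\text{const}$ are complex submanifolds.

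There is an area form $\sigma$ on $\Sigma'$ such that $\Omega\wedge\bar\Omega$ is a constant multiple of $\pi'^*\sigma\wedge\omega_F^k$. Put $\omega=\pi'^*\sigma+\omega_F$. The conformal factor is then constant, and
$$\omega^k=\omega_F^k+k\,\pi'^*\sigma\wedge\omega_F^{k-1}.$$
The second term is closed too, since every term of $d\omega_F$ contains $dz$ or $d\bar z$.
\end{proof}

For example, the product of a circle with the mapping torus of any element of $SL(2k,\Z)$, $k\geq 2$, is a complex manifold.

\section{The Fr\"olicher spectral sequence} \label{sec:Fro}

In this section we prove Theorem \ref{thm:Fro}. We use holomorphic polarizations with $Q$ trivial. In a frame adapted to the flat real structure, the exterior derivative will become an algebraic operator.

Let $\cF^p$ denote the forms having at least $p$ factors of type $(1,0)$. This filtration defines the Fr\"olicher spectral sequence. We recall its Serre duality \cite{Mi}: on an $n$-fold, $d_r^{p,q}$ is non-zero if and only if $d_r^{\,n-p-r,\,n-q+r-1}$ is non-zero.

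\begin{lemma} \label{lem:retract}
Let $X$ be a compact complex $n$-fold. Let $\mathcal C$ be the exterior algebra over $\C$ on a global frame of $T^*X\otimes\C$ whose first $n$ members have type $(1,0)$. Suppose that $d\,\mathcal C\subset\mathcal C$ and that $\int_X$ is non-zero on $\mathcal C^{2n}$. Then the spectral sequence of $\mathcal C$ is a direct summand of the Fr\"olicher spectral sequence.
\end{lemma}

\begin{proof}
The pairing $\int_X\alpha\wedge\tau$ is perfect on $\mathcal C$. For any form $\alpha$, define $R\alpha\in\mathcal C$ by $\int R\alpha\wedge\tau=\int\alpha\wedge\tau$ for all $\tau\in\mathcal C$. Then $R$ is the identity on $\mathcal C$, and it commutes with $d$ by Stokes' theorem. It preserves the filtration, since $\cF^p\mathcal C$ is the annihilator of $\cF^{n-p+1}\mathcal C$.
\end{proof}

\subsection{Two building blocks}
Let $E=\C/(\ell\Z+2\pi i\Z)$, where $e^\ell=(3+\sqrt5)/2$. Let $A$ be a diagonal matrix whose entries $a_j$ are odd integers, occurring in pairs $\pm a$. Since $e^{a\ell}+e^{-a\ell}\in\Z$, the matrix $e^{\ell A}$ preserves a lattice. Let $Y\to E$ be the torus bundle given by
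$$(z,\theta)\sim(z+\ell,e^{-\ell A}\theta)\sim(z+2\pi i,\theta).$$
The forms $e^{a_jz}d\theta_j$ are globally defined. We call $a_j$ the weight of such a form, since its differential is $a_j\,dz\wedge e^{a_jz}d\theta_j$. For a constant matrix $P$, the map $Pe^{zA}$ is a holomorphic polarization as soon as it is a real isomorphism for all $z=is$, $s\in\R$. We take direct sums of the following blocks of real rank four.

\emph{Block I.} Take complex coordinates $u$ and $v$ of weights $1$ and $-1$, and the $(1,0)$-forms
$$e^zdu+\tfrac12e^{-z}d\bar v,\qquad e^{-z}dv+\tfrac12e^zd\bar u.$$
At $z=is$ the polarization is an isometry plus half an isometry, so it is invertible. Each of the two forms is a sum $g=g^++g^-$ of non-zero terms of weights $\pm1$.

\emph{Block II.} Take real coordinates of weights $\pm1,\pm3$, and write $\gamma_a=e^{az}d\theta_a$. The $(1,0)$-forms are
$$f=\gamma_1+\gamma_3+i\gamma_{-3},\qquad f'=\gamma_{-1}-i\gamma_3-\gamma_{-3}.$$
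At $z=is$, divide them by $e^{is}$ and $e^{-is}$ respectively. They take the form $d\theta+\mu\,dt$ of Section 3, with
$$\mu=\begin{pmatrix}e^{2is}&ie^{-4is}\\-ie^{4is}&-e^{-2is}\end{pmatrix},\qquad\det\mathrm{Im}\,\mu=\sin^22s+\cos^24s>0.$$

\subsection{Examples of dimension $r+1$}

\begin{prop} \label{prop:Fro}
For every $r\geq 2$ there is a compact complex manifold of dimension $r+1$, with trivial canonical bundle, on which $d_r^{0,r-1}$ and $d_r^{0,r}$ are both non-zero.
\end{prop}

\begin{proof}
If $r$ is even, let $X=Y$, formed from $r/2$ copies of Block I.

If $r$ is odd, form $Y$ from Block II and $(r-3)/2$ copies of Block I, and let $X=Y\times_ES$. Here $S\to E$ is a primary Kodaira surface. It has a $(1,0)$-form $\zeta$, non-zero on the fibers, with $d\zeta=dz\wedge d\bar z$.

In both cases $\dim X=r+1$, and the product of the listed $(1,0)$-forms with $dz$ is a holomorphic volume form.

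Let $U$ be spanned by $d\bar z$ and the weighted forms, together with $\zeta,\bar\zeta$ when $r$ is odd. Lemma \ref{lem:retract} applies to $\mathcal C=\bigwedge(\C\,dz\oplus U)$. On $\bigwedge U$ we have $d=dz\wedge D$. Here $D$ is the derivation which multiplies each weighted form by its weight, and
$$D\,d\bar z=0,\qquad D\zeta=d\bar z,\qquad D\bar\zeta=-d\bar z.$$
Call a monomial odd or even according to its number of weighted factors. This splits $\mathcal C$ as a filtered complex. On the odd part of $\bigwedge U$ all eigenvalues of $D$ are odd integers, so $D$ is invertible there.

\emph{A criterion.} Let $\xi\in\bigwedge^qU$ be odd, with $q\leq r$, $d\xi\in\cF^r$ and $\xi\notin\cF^1$. We claim that $d_r[\xi]\neq0$. Otherwise $d\xi\in d\cF^1\mathcal C+\cF^{r+1}\mathcal C$. In degrees at most $r+1$, the space $\cF^{r+1}\mathcal C$ is spanned by the volume form, which is even. So $d\xi=d\eta$ for an odd $\eta\in\cF^1\mathcal C$, and we may discard the terms of $\eta$ containing $dz$. Then $D\xi=D\eta$, so $\xi=\eta\in\cF^1$, a contradiction.

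\emph{A formula.} Let $g_1,\dots,g_m$ be distinct $(1,0)$-forms from the copies of Block I, and let $\gamma$ be a form of weight $w$. We allow $\gamma=1$ and $w=0$. Since $g_j^-\equiv-g_j^+$ modulo $\cF^1$, for any function $\phi$ defined on the weights that occur,
$$\phi(D)(\gamma\wedge g_1\wedge\dots\wedge g_m)\equiv\sum_{j=0}^m(-1)^j\binom mj\phi(w+m-2j)\;\gamma\wedge g_1^+\wedge\dots\wedge g_m^+.$$
For $\phi(w)=1/w$, the sum is the partial fraction expansion of
$$R_m(w)=\frac{(-2)^m\,m!}{\prod_{j=0}^m(w+m-2j)}.$$
For $\phi(w)=1/w^2$, it is therefore
$$h_m(w)=-R_m'(w)=R_m(w)\sum_{j=0}^m\frac1{w+m-2j}.$$

\emph{Even $r$.} Put $m=r-1$ and $\xi=D^{-1}(g_1\wedge\dots\wedge g_m)$. Then $d\xi\in\cF^r$, and
$$\xi\equiv R_m(0)\,g_1^+\wedge\dots\wedge g_m^+\not\equiv0.$$
The criterion applies to $\xi$ and to $\xi\wedge d\bar z$.

\emph{Odd $r$.} Put $m=r-3$, $\sigma=f\wedge g_1\wedge\dots\wedge g_m$ and
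$$\xi=D^{-1}\sigma\wedge\zeta-D^{-2}\sigma\wedge d\bar z.$$
Then $d\xi=dz\wedge\sigma\wedge\zeta\in\cF^r$. As $m$ is even, $h_m$ is an even function. Using $\gamma_1\equiv-(\gamma_3+i\gamma_{-3})$ we obtain
$$\xi\equiv\big(h_m(1)-h_m(3)\big)\,(\gamma_3+i\gamma_{-3})\wedge g_1^+\wedge\dots\wedge g_m^+\wedge d\bar z.$$
The form $\gamma_3+i\gamma_{-3}$ is not in the span of $f$ and $f'$. So we only need $h_m(1)\neq h_m(3)$. For $m=0$ these numbers are $1$ and $1/9$. For $m\geq2$, the sum in the formula for $h_m$ equals $\frac1{m+1}$ at $w=1$, and $\frac1{m-1}+\frac1{m+1}+\frac1{m+3}$ at $w=3$. Both are positive, while $R_m(1)/R_m(3)=(m+3)/(1-m)<0$. Thus $h_m(1)$ and $h_m(3)$ have opposite signs.

The form $\zeta+\bar\zeta$ is closed and is congruent to $\bar\zeta$. Hence the criterion applies to $\xi$ and to $\xi\wedge(\zeta+\bar\zeta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Fro}]
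The inequalities only say that the source and the target of $d_r^{p,q}$ lie in $[0,n]^2$. An exact $(n,0)$-form $\alpha$ has $\int\alpha\wedge\bar\alpha=0$, so it vanishes. Hence $d_r^{n-r,r-1}=0$, and by duality $d_r^{0,n}=0$. This proves necessity, and shows that no case survives unless $n\geq r+1$.

By duality, the manifold of Proposition \ref{prop:Fro} has $d_r^{p,q}\neq0$ for
$$(p,q)=(0,r-1),\ (0,r),\ (1,r),\ (1,r+1).$$
Multiply it by a complex torus of dimension $n-r-1$. By the K\"unneth formula these positions can be shifted by any integer vector in $[0,n-r-1]^2$. This gives every pair in the statement.
\end{proof}

\section{Nilmanifolds} \label{sec:nil}

We now prove Corollary \ref{cor:nil}, first in complex dimension three and then in general. Let $X=\Gamma\backslash G$ be a nilmanifold of real dimension $2n\geq6$, and let $\fg$ be the rational Lie algebra determined by $\Gamma$.

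\begin{prop} \label{prop:ideal}
If $\fg$ has an abelian ideal of codimension two, then $X$ is a complex manifold.
\end{prop}

\begin{proof}
Let $H\subset G$ be the corresponding normal subgroup. As the ideal is rational, $\Gamma\cap H$ is a lattice in $H$, and $X$ fibers over $\Gamma H\backslash G\cong T^2$ with fiber $(\Gamma\cap H)\backslash H\cong T^{2n-2}$. The transition maps are affine. Their linear parts come from conjugation by $\Gamma$, so they are unipotent. Theorem \ref{thm:main} applies.
\end{proof}

\subsection{Complex dimension three}

\begin{prop}
Let $\fg$ be a six-dimensional nilpotent Lie algebra over $\mathbb Q$ whose commutator ideal $\fg'$ is abelian. Then $\fg$ has an abelian ideal of dimension four.
\end{prop}

\begin{proof}
We have $\dim\fg'\leq4$, and any subspace containing $\fg'$ is an ideal. The cases $\dim\fg'=0$ and $\dim\fg'=4$ are clear.

Suppose $\dim\fg'=3$. Then $\fg/\fg'$ acts on $\fg'$ by commuting strictly triangular $3\times3$ matrices, which span at most a plane. So some $x\notin\fg'$ centralizes $\fg'$, and $\fg'\oplus\mathbb Qx$ is abelian.

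Suppose $\dim\fg'=2$, and let $\mathfrak c$ be the centralizer of $\fg'$. If $\mathfrak c=\fg$, then $\dim[\mathfrak c,\mathfrak c]=2$. Otherwise $\dim\mathfrak c=5$. In that case the Jacobi identity shows that $[\mathfrak c,\mathfrak c]$ is central, so it has dimension at most one. In both cases an element $x\in\mathfrak c\setminus\fg'$ has a centralizer in $\mathfrak c$ of dimension at least four. Choose $y$ in this centralizer outside $\fg'\oplus\mathbb Qx$. Then $\fg'$, $x$ and $y$ span an abelian ideal.

Suppose $\dim\fg'=1$. The bracket is an alternating form on the five-dimensional space $\fg/\fg'$. Take the preimage of a three-dimensional isotropic subspace.
\end{proof}

In the classification \cite{Sal,CG}, the commutator ideal is non-abelian only for
$$(0,0,12,13,14,34+52)\qquad\text{and}\qquad(0,0,12,13,14+23,34+52).$$
Here the $j$-th entry lists the terms of $de^j$. All other six-dimensional nilmanifolds are therefore complex. They include three of the five types for which \cite{CG} records no known complex or symplectic structure, namely
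$$(0,0,0,12,13,14+35),\quad(0,0,0,12,23,14+35),\quad(0,0,0,0,12,15+34).$$

For the filiform type $(0,0,12,13,14,15)$ the polarization can be written down without any analysis. In a suitable basis of $\pi_1(T^2)$, the monodromy is trivial along one loop and is a single unipotent Jordan block of size four along the other. Let $\Sigma=\C/(\Z+\tau\Z)$, and take the theta functions
$$x(z)=\sum_{m\in\Z}e^{2\pi im^2\tau+4\pi imz},\qquad y(z)=\sum_{m\in\Z+1/2}e^{2\pi im^2\tau+4\pi imz},$$
which have no common zero. Regard $P(z)=P_2(x(z),y(z))$ as a complex $2\times4$ matrix. It has period one, and $P(z+\tau)=e^{-4\pi iz-2\pi i\tau}P(z)$. Let $J$ be a real nilpotent Jordan block of size four. For $\delta>0$ put
$$\Phi(z)=\sum_{j=0}^3\frac1{j!}\Big(\frac{i\delta}{4\pi}\Big)^jP^{(j)}(z)\,J^j.$$
The Leibniz rule gives
$$\Phi(z+1)=\Phi(z),\qquad\Phi(z+\tau)=e^{-4\pi iz-2\pi i\tau}\,\Phi(z)\,e^{\delta J}.$$
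For small $\delta$, the map $\Phi(z)$ is a real isomorphism on a closed period parallelogram, because $P(z)$ is. Hence it is one for all $z$. All regular unipotent matrices are conjugate over $\R$, so $\Phi$ is a holomorphic polarization of the required flat bundle. Proposition \ref{prop:cx} then takes care of the Euler class.

\subsection{General dimension}

The standard filiform Lie algebra of dimension $2n$ has a basis $e_1,\dots,e_{2n}$ whose only non-zero brackets are
$$[e_1,e_j]=e_{j+1},\qquad 2\leq j\leq 2n-1.$$
Its commutator ideal is abelian, has codimension two, and is rational for every lattice. By Proposition \ref{prop:ideal}, all of its nilmanifolds are complex when $n\geq3$. This completes the proof of Corollary \ref{cor:nil}.

The same argument applies to every nilpotent Lie algebra of even dimension at least six whose commutator ideal is abelian of codimension two. In the filiform case the resulting complex $n$-fold is aspherical, and its fundamental group is nilpotent of class $2n-1$. By \cite{GR}, no left-invariant complex structure exists on it.

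\begin{thebibliography}{CGKM}

\bibitem[Au]{Au} D. Auroux, \emph{Asymptotically holomorphic families of symplectic submanifolds}, Geom. Funct. Anal. 7 (1997), 971--995.

\bibitem[BR]{BR} L. Bigalke and S. Rollenske, \emph{Erratum to: The Fr\"olicher spectral sequence can be arbitrarily non-degenerate}, Math. Ann. 358 (2014), 1119--1123.

\bibitem[Bl]{Bl} A. Blanchard, \emph{Sur les vari\'et\'es analytiques complexes}, Ann. Sci. \'Ecole Norm. Sup. 73 (1956), 157--202.

\bibitem[Cal]{Cal} E. Calabi, \emph{Construction and properties of some 6-dimensional almost complex manifolds}, Trans. Amer. Math. Soc. 87 (1958), 407--438.

\bibitem[Cat]{Cat} F. Catanese, \emph{Deformation in the large of some complex manifolds, I}, Ann. Mat. Pura Appl. 183 (2004), 261--289.

\bibitem[CG]{CG} G. Cavalcanti and M. Gualtieri, \emph{Generalized complex structures on nilmanifolds}, J. Symplectic Geom. 2 (2004), 393--410.

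\bibitem[CGKM]{CGKM} L. Cavenaghi, L. Grama, L. Katzarkov and P. Muniz Martins, \emph{The cohomology of solvmanifold SYZ mirrors}, arXiv:2604.19303.

\bibitem[CFG]{CFG} L. Cordero, M. Fern\'andez and A. Gray, \emph{The Fr\"olicher spectral sequence for compact nilmanifolds}, Illinois J. Math. 35 (1991), 56--67.

\bibitem[Do]{Do} S. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996), 666--705.

\bibitem[Fei]{Fei} T. Fei, \emph{A construction of non-K\"ahler Calabi--Yau manifolds and new solutions to the Strominger system}, Adv. Math. 302 (2016), 529--550.

\bibitem[FGG]{FGG} M. Fern\'andez, M. Gotay and A. Gray, \emph{Compact parallelizable four dimensional symplectic and complex manifolds}, Proc. Amer. Math. Soc. 103 (1988), 1209--1212.

\bibitem[GR]{GR} M. Goze and E. Remm, \emph{Non existence of complex structures on filiform Lie algebras}, Comm. Algebra 30 (2002), 3777--3788.

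\bibitem[LTY]{LTY} S.-C. Lau, L.-S. Tseng and S.-T. Yau, \emph{Non-K\"ahler SYZ mirror symmetry}, Comm. Math. Phys. 340 (2015), 145--170.

\bibitem[Mi]{Mi} A. Milivojevi\'c, \emph{Another proof of the persistence of Serre symmetry in the Fr\"olicher spectral sequence}, Complex Manifolds 7 (2020), 141--144.

\bibitem[Na]{Na} I. Nakamura, \emph{Complex parallelisable manifolds and their small deformations}, J. Differential Geom. 10 (1975), 85--112.

\bibitem[Sal]{Sal} S. Salamon, \emph{Complex structures on nilpotent Lie algebras}, J. Pure Appl. Algebra 157 (2001), 311--333.

\bibitem[So]{So} A. Sommese, \emph{Quaternionic manifolds}, Math. Ann. 212 (1975), 191--214.

\bibitem[St]{St} J. Stelzig, \emph{On linear combinations of cohomological invariants of compact complex manifolds}, Adv. Math. 407 (2022), 108560.

\bibitem[SW]{SW} J. Stelzig and S. Wilson, \emph{A $dd^c$-type condition beyond the K\"ahler realm}, J. Inst. Math. Jussieu 23 (2024).

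\bibitem[Ta]{Ta} C. Taubes, \emph{The existence of anti-self-dual conformal structures}, J. Differential Geom. 36 (1992), 163--253.

\bibitem[Yau]{Yau} S.-T. Yau, \emph{Open problems in geometry}, Proc. Sympos. Pure Math. 54, Part 1 (1993), 1--28.

\end{thebibliography}

\end{document}
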